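\documentclass[a4paper,12pt]{amsart}
\usepackage{amsmath,amsthm,amssymb,mathrsfs}
\usepackage[margin=2.6cm]{geometry}
\usepackage[colorlinks]{hyperref}
\allowdisplaybreaks
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\E}{\mathbb E}
\newcommand{\PP}{\mathbb P}
\newcommand{\W}{\mathbb W}
\newcommand{\D}{\mathbb D}
\newcommand{\Law}{\mathscr L}
\newcommand{\Cc}{\mathscr C}
\newcommand{\Hh}{\mathcal H}
\newcommand{\e}{\mathrm e}
\newcommand{\sd}{\operatorname{sd}}
\newcommand{\Var}{\operatorname{Var}}
\newcommand{\dist}{\operatorname{dist}}

\begin{document}

\title{Lower Bounds for Diffusion Sampling with Exact Scores}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $\mu$ be a Gaussian smoothing of a probability measure on $\{-1,1\}^d$. A diffusion sampler has access to $\mu$ through the scores
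$$s_t=\nabla\log\big(\mu*N(0,tI_d)\big),\qquad t\ge0.$$
We prove that every sampler needs at least of order $(d/\log d)^{1/3}$ score evaluations in the worst case. This holds even if the evaluations are exact, computation is unrestricted, and a total variation error of $0.99$ is allowed. If the exact densities are supplied too, at least of order $(d/\log d)^{1/4}$ evaluations are needed. The Euler--Maruyama scheme (DDPM) with exact scores needs at least of order $d$ steps for every choice of step sizes, which matches the known upper bound up to logarithms. Earlier polynomial lower bounds for general samplers rest on an error in the scores and become void as that error tends to zero.
\end{abstract}

\maketitle
\setcounter{tocdepth}{2}
\tableofcontents

\section{Introduction}

Let $\mu$ be a probability measure on $\R^d$. Write $\mu_t$ both for $\mu*N(0,tI_d)$ and for its density, and let $s_t:=\nabla\log\mu_t$. The stochastic differential equation
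\begin{equation}\label{SDE}
\mathrm dX_u=s_{T-u}(X_u)\,\mathrm du+\mathrm dB_u,\qquad 0\le u\le T,
\end{equation}
driven by a Brownian motion $B$, carries $\mu_T$ to $\mu$. Diffusion models draw samples by discretizing it; see \cite{HJA,CCL}. For noise levels $T=t_0>\dots>t_n\ge0$ and step sizes $\eta_k:=t_k-t_{k+1}$, the Euler--Maruyama (EM) scheme reads
\begin{equation}\label{EM}
Y_{k+1}=Y_k+\eta_ks_{t_k}(Y_k)+\sqrt{\eta_k}\,\zeta_k,\qquad 0\le k<n,
\end{equation}
with independent standard Gaussian vectors $\zeta_k$. Up to rescaling, this is a form of the DDPM sampler. The cost of \eqref{EM} and of its many refinements is measured by the number of score evaluations.

We ask how small this number can be for \emph{any} method when the scores are known \emph{exactly}. A \emph{sampler} is a measurable randomized procedure that chooses queries $(t,y)\in[0,\infty)\times\R^d$, receives the vectors $s_t(y)$, and finally returns a point $Y\in\R^d$. Each query may depend on all earlier answers, and there is no limit on computation or precision. We measure the error by the total variation distance $\W_0$ and the Wasserstein distance $\W_1$,
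$$\W_0(\mu,\mu'):=\sup_{0\le f\le1}|\mu(f)-\mu'(f)|,\qquad \W_1(\mu,\mu'):=\sup_{\mathrm{Lip}(f)\le1}|\mu(f)-\mu'(f)|.$$
To bound both from below at once, put $\D:=\min\{\W_0,\,6d^{-1/2}\W_1\}$. All our targets satisfy the following condition.

\begin{enumerate}
\item[$(A0)$] $d\ge2$ and $\mu=\nu*N(0,\frac1{16}I_d)$ for a probability measure $\nu$ on $\Omega:=\{-1,1\}^d$.
\end{enumerate}

This is a special case of the ``bounded plus noise'' assumption of \cite{GCS,XP}. The following bounds are known under that assumption.

Benton, De Bortoli, Doucet and Deligiannidis \cite{BDDD} showed that $\widetilde O(d)$ steps give a small constant error in $\W_0$. Li and Yan \cite{LY} obtained the rate $\widetilde O(d/n)$ for DDPM. Chen, Chewi, Daskalakis and Rakhlin \cite{CCDR} reach error $\delta$ with $d\cdot\mathrm{polylog}(d/\delta)$ queries. In the other direction, Jiao, Zhou and Li \cite{JZL} showed that DDPM with a standard schedule needs $\sqrt d$ steps, in order of magnitude, for a Gaussian target.

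The first lower bound for general samplers is due to Xun and Price \cite{XP}. If the oracle may err by $\varepsilon$ in $L^2$, at least of order
$$\frac d{\sqrt{dH}+H},\qquad H:=\log(d/\varepsilon),$$
queries are needed. For polynomially small $\varepsilon$ this is $\sqrt{d/\log d}$. When the error must have subexponential tails, they obtain $d^{1/4}$. Approximate oracles are also the setting of the related work \cite{CW} on discrete diffusions and \cite{KW} on parallel samplers. Liu \cite{Liu} proves a bit-complexity lower bound for Gaussian targets.

The bound of \cite{XP} is void once $\varepsilon\le\e^{-d}$, and for a good reason. Distinct scores are distinct analytic functions. Hence one exact query at a random point identifies the target within any countable family, and in particular within the hard family of \cite{XP}. Moreover, for well-conditioned log-concave targets, $d^{o(1)}$ exact gradient queries were recently shown to suffice \cite{OAI}. It has therefore remained possible that the polynomial cost of diffusion sampling is caused by score error alone. To our knowledge, no polynomial lower bound for general samplers with exact scores was known. Our results exclude this possibility.

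\begin{itemize}
\item[1.] By Theorem \ref{T1}, a sampler with $\W_0$-error at most $0.99$ on all targets in $(A0)$ makes
$$q\ge c_0(d/\log d)^{1/3}$$
exact queries. Exact scores meet every accuracy requirement, so this also raises the exponent $1/4$ of \cite{XP} for subexponential errors to $1/3$.
\item[2.] Suppose that each query also returns $\mu_t(y)$, and that the queries are made in $r$ rounds. By Theorem \ref{T2}, such a sampler satisfies
$$r^3q\ge c_0d/\log d,\qquad\text{and hence}\qquad q\ge c_0(d/\log d)^{1/4}.$$
\item[3.] By Theorem \ref{T3}, the scheme \eqref{EM} with exact scores needs $n\ge c_0d$ steps, whatever the step sizes. Thus the linear dependence on $d$ in \cite{LY} is optimal up to logarithms.
\end{itemize}
We do not determine the optimal exponents in the first two results.

The method shares some tools with the work of Li, Wang and Xu \cite{LWX} on Langevin algorithms with H\"older drift. They split a global error into one-step errors by the domino decomposition of \cite{PP,CSX}. They then move these errors onto the Gaussian noise, by an explicit Cameron--Martin direction and by Girsanov's theorem with Pinsker's inequality. We use similar tools to show that two oracles cannot be told apart. An exact oracle has no noise, so we build a small Gaussian field into the target itself. A domino decomposition over the \emph{coordinates}, iterated twice for each query, gives an explicit direction of this field that reproduces all the informative parts of the answers. Its cost is a factor $d^{O(q)}$, however close together the queries lie (Lemma \ref{Lint}). A domino decomposition over the \emph{queries}, with Pinsker's inequality, then handles adaptivity (Lemma \ref{Ldom}).

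Two constructions are borrowed. The random code of hidden size in Section 2, which is visible only in a narrow window, is that of \cite{XP}. The hidden partition with increasing thresholds in Section 3 goes back to \cite{KUW}, and was used for sampling from conditional marginals in \cite{AGR}.

Section 2 treats the score oracle and contains the main lemmas. Section 3 adds density values, and Section 4 deals with the EM scheme.

We write $\Law(Y)$ for the law of $Y$, $|\cdot|$ for the Euclidean norm, $\sd$ for standard deviation, and $[d]:=\{1,\dots,d\}$. The letters $C,c_0$ denote positive absolute constants, which may change from line to line. The symbol $\widetilde O$ hides logarithmic factors.

\section{Lower bound in $\W_0$ and $\W_1$: the score oracle case}

\subsection{Main result and an example}

In this section the sampler is restricted only by its number of queries.

\begin{enumerate}
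\item[$(A1)$] The sampler makes at most $q\ge1$ queries, and the answer to $(t,y)$ is $s_t(y)$.
\end{enumerate}

\begin{thm}\label{T1}
For every sampler satisfying $(A1)$ there is a target $\mu$ satisfying $(A0)$ on which its output $Y$ obeys
$$\D(\Law(Y),\mu)\ge1-C\sqrt{\frac{q^3\log d}d}.$$
\end{thm}

The proof uses the following description of the oracle. Let $\lambda$ be the uniform law on $\Omega$. For $S\subset[d]$ and $p\in[-1,1]^d$, put
$$\chi_S(x):=\prod_{i\in S}x_i,\qquad K_p(x):=\prod_{i=1}^d(1+p_ix_i).$$
Then $K_p\lambda$ is the product law with mean $p$. We identify $f:\Omega\to\R$ with its multilinear extension $f(p):=\lambda(fK_p)$. \emph{Products of functions are always formed on $\Omega$ and then extended.} Note that $(ff')(p)=f(p)f'(p)$ if $f$ and $f'$ depend on disjoint sets of coordinates.

Let $\nu$ be proportional to $\rho\lambda$ with $\rho>0$. For a query $(t,y)$, set $\tau:=t+\frac1{16}$ and $p_i:=\tanh(y_i/\tau)$. Since $\e^{\langle x,y\rangle/\tau}=K_p(x)\prod_i\cosh(y_i/\tau)$, we have
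\begin{align}
\mu_t(y)&=\frac{\rho(p)}{\rho(0)}\,(2\pi\tau)^{-d/2}\,\e^{-(|y|^2+d)/(2\tau)}\prod_{i=1}^d\cosh(y_i/\tau),\label{dens}\\
s_t(y)&=\frac{p-y+v_\rho(p)}\tau,\quad v_\rho(p):=\frac{\lambda((x-p)K_p\rho)}{\rho(p)}=\Big((1-p_i^2)\frac{\partial_i\rho(p)}{\rho(p)}\Big)_{i\le d}.\label{score}
\end{align}
Thus a score query can be answered from $\nabla\rho(p)/\rho(p)$. We prove the theorem for samplers that may ask for this vector at any $p\in[-1,1]^d$.

\medskip
\noindent\textbf{Example 2.1.} Let $X\sim\nu$ be observed through independent channels, one for each coordinate. The posterior is proportional to $K_p\rho\lambda$ for some $p\in[-1,1]^d$, and its mean is $p+v_\rho(p)$. Erasures, as in masked diffusion, give $p\in\{-1,0,1\}^d$. Bit flips, as in uniform discrete diffusion, give $|p_1|=\dots=|p_d|$. Hence Theorem \ref{T1} also holds for samplers that freely combine exact Gaussian, masked and uniform denoisers. It applies to sampling $\nu$ in total variation as well, since adding noise turns a sample of $\nu$ into one of $\mu$.

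\subsection{Proof of Theorem \ref{T1}}

Our targets put almost all their mass near a small set $\Cc\subset\Omega$. The first lemma reduces the theorem to showing that the sampler misses
$$\Cc^+:=\{y\in\R^d:\dist(y,\Cc)\le\sqrt d/2\}.$$

\begin{lem}\label{Lfar}
Assume $(A0)$. For every nonempty $\Cc\subset\Omega$ and every random vector $Y$,
\begin{equation}\label{far1}
\D(\Law(Y),\mu)\ge1-\PP(Y\in\Cc^+)-\nu(\Omega\setminus\Cc)-\e^{-d/18}.
\end{equation}
If $\Cc$ consists of $N$ random points, each with law $\lambda$, then
\begin{equation}\label{far2}
\PP(y\in\Cc^+)\le N\e^{-d/8},\qquad y\in\R^d.
\end{equation}
\end{lem}

\begin{proof}
Let $\phi:=1\wedge(6d^{-1/2}\dist(\cdot,\Cc)-2)^+$. It takes values in $[0,1]$, is $6d^{-1/2}$-Lipschitz, equals $1$ outside $\Cc^+$, and vanishes within distance $\sqrt d/3$ of $\Cc$. A standard Gaussian vector has norm above $\frac43\sqrt d$ with probability at most $\e^{-d/18}$. So $\mu(\phi)\le\nu(\Omega\setminus\Cc)+\e^{-d/18}$, and \eqref{far1} follows.

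If $x\in\Omega$ and $|y-x|^2\le d/4$, then $x_iy_i\le0$ for at most $d/4$ indices. By Hoeffding's inequality, the set of such $x$ has $\lambda$-measure at most $\e^{-d/8}$.
\end{proof}

We next estimate what a random set looks like from a fixed point $p$. For $B\subset[d]$, a \emph{random code of size $N$ on $B$} consists of independent uniform points $X^1,\dots,X^N$ of $\{-1,1\}^B$. Its density is
$$c(x):=\frac{2^{|B|}}N\sum_{l=1}^N1_{\{x_B=X^l\}}.$$
Define
$$\iota(u):=\frac12\sum_\pm(1\pm u)\log(1\pm u)\in[0,\log2],\qquad I_B(p):=\sum_{i\in B}\iota(p_i),\qquad I:=I_{[d]},$$
and the seminorm
$$[f]_p:=\sum_{S\subset[d]}d^{-|S|}\,|(f\chi_S)(p)|.$$
Since $\sum_Sd^{-|S|}\le\e$, we have $[f]_p\le\e\,\lambda(|f|K_p)$. If $f$ and $f'$ depend on disjoint sets of coordinates, the sum factorizes and gives $[ff']_p\le[f]_p[f']_p$. The next lemma is a fractional moment bound of the kind used in channel resolvability; compare \cite{Hay}.

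\begin{lem}\label{Lcode}
Let $c$ be the density of a random code of size $N$ on $B$. Let $|B|\le n$, $0<\Delta\le2n$ and $p\in[-1,1]^d$. Then $\E[c]_p\le\e$, and the following hold.
\begin{enumerate}
\item[$(1)$] If $I_B(p)\le\log N-\Delta$, then $\E[c-1]_p\le6\e^{-\Delta^2/(12n)}$.
\item[$(2)$] If $I_B(p)\ge\log N+\Delta$, then $\E\big(1\wedge[c]_p\big)\le6\e^{-\Delta^2/(12n)}$.
\end{enumerate}
\end{lem}

\begin{proof}
The first claim follows from $[c]_p\le\e\,c(p)$ and $\E c(p)=1$.

For $|u|\le1$ let $\psi_u(s):=\log\big(\frac12\sum_\pm(1\pm u)^{1+s}\big)$. Then $\psi_u(0)=0$ and $\psi_u'(0)=\iota(u)$. For $|s|\le\frac12$,
\begin{equation}\label{psi}
\psi_u''(s)\le\frac{\sum_\pm(1\pm u)^{1+s}\log^2(1\pm u)}{\sum_\pm(1\pm u)^{1+s}}\le16\e^{-2}+2^{3/2}\log^22\le4.
\end{equation}
Put $K_l:=\prod_{i\in B}(1+p_iX^l_i)$ and $s:=\Delta/(4n)$. By \eqref{psi}, $\E K_l^{1\pm s}\le\e^{\pm sI_B(p)+2s^2n}$. Note that $2s^2n-s\Delta=-\Delta^2/(8n)$.

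(1) The variable $(c\chi_S)(p)$ is an average of $N$ i.i.d.\ terms with mean $\chi_S(p)$, and the $l$-th term is bounded by $K_l$ in absolute value. Symmetrization, Jensen's inequality for the random signs, and subadditivity of $u\mapsto u^{(1+s)/2}$ give
$$\E\big|((c-1)\chi_S)(p)\big|^{1+s}\le2^{1+s}N^{-s}\,\E K_1^{1+s}\le2^{1+s}\e^{-\Delta^2/(8n)}.$$
As $1+s\le\frac32$, the first moment is at most $2\e^{-\Delta^2/(12n)}$. Now sum over $S$ with weights $d^{-|S|}$.

(2) By subadditivity, $\E(1\wedge c(p))\le\E\,c(p)^{1-s}\le N^s\E K_1^{1-s}\le\e^{-\Delta^2/(8n)}$. It remains to use $[c]_p\le\e\,c(p)$.
\end{proof}

Lemma \ref{Lcode} is not enough against exact answers, because a sampler can combine them so that the main terms cancel. We must therefore control all their linear combinations. Let $\partial_0$ be the identity. A \emph{jet functional at $p^1,\dots,p^q$} is a map of the form
$$\Lambda f=\sum_{j=1}^q\sum_{i=0}^d\alpha_{ji}\,\partial_if(p^j),\qquad\alpha_{ji}\in\R.$$
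For any linear functional $\Lambda$ on $\R^\Omega$, any $f\in\R^\Omega$ and any finite list $\Hh$ of points, set
$$\|\Lambda\|^2:=\sum_{S\subset[d]}d^{-2|S|}(\Lambda\chi_S)^2,\qquad\Lambda^f:=\Lambda(f\,\cdot),\qquad[f]_\Hh:=\sum_{h\in\Hh}[f]_h.$$
From now on $M:=(2d)^{2q}$. In particular $d^2\le M$ and $q(d+1)\le M$.

The following lemma is the key step. It needs no separation between the points and no bound on the coefficients $\alpha_{ji}$. The expansion in its proof is a multilinear relative of the interpolation formulas of Newton and Kergin \cite{Ke}.

\begin{lem}\label{Lint}
For any $p^1,\dots,p^q\in[-1,1]^d$ there is a list $\Hh$ of at most $M$ points of $[-1,1]^d$, depending measurably on $p^1,\dots,p^q$, such that
\begin{equation}\label{int1}
\|\Lambda^f\|\le M\,[f]_\Hh\,\|\Lambda\|
\end{equation}
for every $f\in\R^\Omega$ and every jet functional $\Lambda$ at these points. Moreover,
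\begin{equation}\label{int2}
\min_jI(p^j)-6q^2\le I(h)\le\max_jI(p^j)+6q^2,\qquad h\in\Hh.
\end{equation}
\end{lem}

\begin{proof}
(a) We use the Steinitz lemma in the form of \cite{GS}: finitely many vectors in the unit ball of a $q$-dimensional normed space, with sum zero, can be ordered so that all partial sums have norm at most $q$. Apply it, with the maximum norm, to the vectors $(\iota(p^j_i)-I(p^j)/d)_{j\le q}$, $i\in[d]$. Relabel the coordinates by the lexicographically first such ordering. Then for every interval $J\subset[d]$ and every $j$,
\begin{equation}\label{stein}
\Big|I_J(p^j)-\frac{|J|}dI(p^j)\Big|\le2q.
\end{equation}

(b) Replacing the coordinates of $p$ by those of $z$ one at a time gives the domino decomposition
\begin{equation}\label{domino}
f(p)=f(z)+\sum_{i=1}^d(p_i-z_i)\,\partial_if(z_{<i},p_{>i}).
\end{equation}
Here $\partial_if$ does not depend on the $i$-th coordinate, since $f$ is multilinear. Put $z^{2j-1}=z^{2j}:=p^j$. Apply \eqref{domino} with $z=z^1$. Then apply it with $z=z^2$ to each function $p_{>i}\mapsto\partial_if(z^1_{<i},p_{>i})$, and continue up to $z^{2q}$. This yields
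\begin{equation}\label{newton}
f(p)=\sum_{k=0}^{2q-1}\ \sum_{i_1<\dots<i_k}\partial_{i_1}\cdots\partial_{i_k}f(z^{\mathbf i})\prod_{l=1}^k(p_{i_l}-z^l_{i_l})+\mathcal R(p).
\end{equation}
The point $z^{\mathbf i}$ agrees with $z^{l+1}$ on the coordinates $i_l<i<i_{l+1}$, for $0\le l\le k$, where $i_0:=0$ and $i_{k+1}:=d+1$. Each term of $\mathcal R$ is a polynomial multiple of a product $\prod_{l=1}^{2q}(p_{i_l}-z^l_{i_l})$. Two factors of this product vanish at $p^j$. Hence $\mathcal R$ and $\nabla\mathcal R$ vanish at every $p^j$, and $\Lambda\mathcal R=0$.

(c) For each $k<2q$ and each $i_1<\dots<i_k$, put into $\Hh$ the $2^k$ points obtained from $z^{\mathbf i}$ by giving the coordinates $i_1,\dots,i_k$ the values $\pm1$. The list has at most $\sum_{k<2q}(2d)^k\le M$ entries. The derivative in \eqref{newton} equals $2^{-k}$ times a signed sum of the values of $f$ at these $2^k$ points. Expanding the product and using $|\Lambda\chi_S|\le d^{|S|}\|\Lambda\|$, we also get
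$$\Big|\Lambda\prod_{l=1}^k(p_{i_l}-z^l_{i_l})\Big|\le2^kd^k\|\Lambda\|.$$
Therefore $|\Lambda f|\le M\|\Lambda\|\sum_{h\in\Hh}|f(h)|$. Apply this to each $f\chi_S$. Since $\|\Lambda^f\|\le\sum_Sd^{-|S|}|\Lambda(f\chi_S)|$, we obtain \eqref{int1}.

Each $h\in\Hh$ consists of at most $2q$ intervals copied from the points $p^j$, and of fewer than $2q$ other coordinates. By \eqref{stein}, $I(h)$ is within $4q^2+2q\le6q^2$ of a convex combination of the numbers $I(p^j)$. This proves \eqref{int2}.
\end{proof}

The last lemma deals with adaptivity. Let $g$ be a standard Gaussian vector. An \emph{affine oracle} $A$ assigns to each question $z$, measurably, a real affine function $A_z$ of $g$, and answers $z$ with $A_z(g)$. We call a fixed sequence $z_1,\dots,z_m$ \emph{$\delta$-good} for two such oracles $A,A'$ if
\begin{equation}\label{good}
\Big\|\sum_{l=1}^m\alpha_l(A'_{z_l}-A_{z_l})\Big\|_{L^2}\le\delta\,\sd\Big(\sum_{l=1}^m\alpha_lA_{z_l}\Big)\qquad\text{for all }\alpha\in\R^m.
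\end{equation}
Here the $L^2$ norm and $\sd$ refer to $g$ alone, with the questions held fixed. Initial segments of a $\delta$-good sequence are $\delta$-good.

\begin{lem}\label{Ldom}
Let a deterministic procedure ask at most $m$ questions adaptively. Let $P$ and $P'$ be the laws of its sequence of answers under $A$ and $A'$. Then
$$\W_0(P,P')\le P(\text{the questions asked are not $\delta$-good})+C\delta m^{3/2}.$$
\end{lem}

\begin{proof}
We may assume $\delta\le1/10$. Each question is determined by the earlier answers. So, by induction on $l$, the law of $g$ given the first $l-1$ answers is the standard Gaussian law conditioned on the corresponding affine equations, just as if the questions had been fixed in advance. (This fact is standard in average-case complexity \cite{TWW}.) Let $Q_l$ and $Q_l'$ be the resulting conditional laws of the $l$-th answer under $A$ and $A'$.

Couple the two runs optimally at each step for as long as they agree. Decomposing according to the first disagreement gives
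\begin{equation}\label{dom2}
\W_0(P,P')\le P(\text{not $\delta$-good})+\sum_{l=1}^m\E_P\big[1_{\{z_1,\dots,z_l\text{ is $\delta$-good}\}}\W_0(Q_l,Q_l')\big].
\end{equation}

Fix a $\delta$-good sequence $z_1,\dots,z_l$. Apply the Gram--Schmidt process in $L^2$ to $1,A_{z_1},\dots,A_{z_l}$, omitting dependent terms. It produces $1$ and independent standard Gaussian variables $\xi=(\xi_1,\dots,\xi_k)$. Let $\xi'$ be the same linear combinations of $1,A'_{z_1},\dots,A'_{z_l}$. By \eqref{good}, we have $\|\langle\alpha,\xi'-\xi\rangle\|_{L^2}\le\delta|\alpha|$ for all $\alpha\in\R^k$. Hence $\xi'$ is Gaussian, with
\begin{equation}\label{cov}
|\E\xi'|\le\delta,\qquad\|\mathrm{Cov}(\xi')-I_k\|_{\mathrm{op}}\le3\delta.
\end{equation}
Again by \eqref{good}, every affine relation among the $A_{z_i}$ also holds among the $A'_{z_i}$.

If $A_{z_l}$ is an affine function of the earlier $A_{z_i}$, it follows that $Q_l=Q_l'$. Otherwise, up to a common affine change of variable, $Q_l$ is $N(0,1)$ and $Q_l'$ is the law of $\xi_k'$ given $\xi'_{<k}=u$, where $u$ is the observed value of $\xi_{<k}$. By \eqref{cov} and the Gaussian regression formula, the latter law has mean at most $C\delta(1+|u|)$ in absolute value and variance in $[1-3\delta,1+3\delta]$. Pinsker's inequality gives $\W_0(Q_l,Q_l')\le C\delta(1+|u|)$.

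Under $P$, each coordinate of $u$ is a standardized answer, which is standard Gaussian given the answers before it. So $\E_P|u|^2\le m$, and the lemma follows from \eqref{dom2}.
\end{proof}

The Gaussian field that we build into the target is
\begin{equation}\label{mask}
w:=1+\frac1d\sum_{S\subset[d]}d^{-|S|}g_S\chi_S,
\end{equation}
where the $g_S$ are independent standard Gaussian variables. Markov's inequality gives
\begin{equation}\label{pos}
\PP\big(\max_\Omega|w-1|>\tfrac12\big)\le6/d.
\end{equation}
For fixed $\Lambda$ and $f$, we have $|\Lambda f|\le\|\Lambda^f\|$, and therefore
\begin{equation}\label{iso}
\sd\big(\Lambda(fw)\big)=\frac1d\|\Lambda^f\|,\qquad\|\Lambda(fw)\|_{L^2}\le2\|\Lambda^f\|.
\end{equation}

\begin{proof}[Proof of Theorem \ref{T1}]
We may assume $q^3\log d\le c_0d$ for a small $c_0$, since otherwise the claim is trivial. Then $d$ is large, and
$$\Delta:=(120\,d\log M)^{1/2}\quad\text{satisfies}\quad6q^2\le\Delta\le2d.$$
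We may also assume that the sampler makes exactly $q$ queries and returns a point whatever answers it receives. We call its internal randomness the seed.

(a) \emph{The target and two oracles.} Let $N$ be uniform on $\{2^j:1\le j\le d/8\}$. Let $\Cc$ be a random code of size $N$ on $[d]$, with density $c$. Independently, take $w$ as in \eqref{mask}, and put
$$\rho:=(d^{-1}+c)\,w.$$
On the event $\mathcal E:=\{\max_\Omega|w-1|\le\frac12\}$ we have $\rho>0$. There it defines a target, with $\nu(\Omega\setminus\Cc)\le3/d$.

Let $\beta(p):=1+d^{-1}$ if $I(p)<\log N$, and $\beta(p):=d^{-1}$ otherwise. For fixed $N$ and $c$, define two affine oracles on the questions $(p,i)$, $0\le i\le d$, by
$$A_{p,i}:=\partial_iw(p),\qquad A'_{p,i}:=\partial_i\rho(p)/\beta(p).$$
We run the sampler with either oracle as follows. At each of its query points we ask all $d+1$ questions, and give it the last $d$ answers divided by the first (or zero, if the first vanishes). The factor $\beta$ cancels. So on $\mathcal E$ the run with $A'$ is the true run on the target. The run with $A$ is independent of $(N,c)$. Denote its query points by $p^1,\dots,p^q$.

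(b) \emph{An event of high probability.} By this independence, outside an event of probability $Cq\Delta/d$ we have $|I(p^j)-\log N|\ge2\Delta$ for all $j$. Split the points into a first group, with $I(p^j)<\log N$, and a second group, with $I(p^j)>\log N$. Let $\Hh$, $\Hh_1$ and $\Hh_2$ be the lists that Lemma \ref{Lint} assigns to all the points, to the first group and to the second group. A group is padded to $q$ points by repetition, and an empty group gets the empty list. By \eqref{int2},
$$I\le\log N-\Delta\ \text{ on }\Hh_1,\qquad I\ge\log N+\Delta\ \text{ on }\Hh_2.$$
Given $N$, the lists are independent of $c$. Also $\e^{-\Delta^2/(12d)}=M^{-10}$. So by Lemma \ref{Lcode} and Markov's inequality, outside a further event of probability $C/M$,
\begin{equation}\label{event}
[c]_\Hh\le M^2,\qquad[c-1]_{\Hh_1}\le M^{-8},\qquad[c]_{\Hh_2}\le M^{-8}.
\end{equation}

(c) \emph{On this event the questions are good.} Let $\Lambda=\Lambda_1+\Lambda_2$ be a jet functional at $p^1,\dots,p^q$, where $\Lambda_i$ collects the terms of the $i$-th group. Put $L:=\|\Lambda_1\|+\|\Lambda_2\|$. By \eqref{int1} and \eqref{event},
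\begin{equation}\label{three}
\|\Lambda^c\|\le M^3\|\Lambda\|,\qquad\|\Lambda_1^{c-1}\|+\|\Lambda_2^c\|\le M^{-7}L.
\end{equation}
We first bound the cancellation between the two groups. The identity
$$\Lambda_1=\Lambda^c-\Lambda_1^{c-1}-\Lambda_2^c$$
and \eqref{three} give
$$L\le\|\Lambda\|+2\|\Lambda_1\|\le3M^3\|\Lambda\|+2M^{-7}L.$$
Hence $L\le6M^3\|\Lambda\|$.

The linear combination of the $A_{p^j,i}$ with the coefficients of $\Lambda$ is $\Lambda w$. By \eqref{iso}, $\sd(\Lambda w)=\|\Lambda\|/d$. The same combination of the differences $A'_{p^j,i}-A_{p^j,i}$ is
$$\frac{\Lambda_1((c-1)w)}{1+d^{-1}}+d\,\Lambda_2(cw).$$
By \eqref{iso} and \eqref{three}, its $L^2$ norm is at most
$$2dM^{-7}L\le12dM^{-4}\|\Lambda\|\le12M^{-3}\sd(\Lambda w).$$
Thus \eqref{good} holds with $\delta=12M^{-3}$.

(d) \emph{Conclusion.} Apply Lemma \ref{Ldom}, with $m=q(d+1)\le M$, conditionally on $(N,c)$ and the seed. Then average. By (b) and (c), the joint laws of $(\Cc,Y)$ in the two runs differ by at most $Cq\Delta/d+C/M$ in $\W_0$. In the run with $A$, \eqref{far2} gives $\PP(Y\in\Cc^+)\le(2/\e)^{d/8}$. So in the run with $A'$,
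$$\PP(Y\in\Cc^+)\le C\sqrt{q^3(\log d)/d}.$$
By \eqref{pos}, $\PP(\mathcal E)\ge\frac12$. Hence for some realization of $(N,c,w)$ in $\mathcal E$, the probability of $\{Y\in\Cc^+\}$ over the seed is at most twice this bound. Applying \eqref{far1} to this target proves the theorem.
\end{proof}

\section{Lower bound in $\W_0$: the score and density oracle case}

\subsection{Main result and an example}

Density values reveal the factor $\beta$ of the last proof, and so allow a binary search for $N$. A different family of targets is therefore needed for the following samplers.

\begin{enumerate}
\item[$(A2)$] The sampler makes at most $q\ge1$ queries in total, in $r\ge1$ rounds. The queries of a round depend only on the seed and on the answers of earlier rounds. The answer to $(t,y)$ is the pair $(\mu_t(y),s_t(y))$.
\end{enumerate}

\begin{thm}\label{T2}
There is an absolute constant $c_0>0$ with the following property. For every sampler satisfying $(A2)$ with $r^3q\log d\le c_0d$, there is a target $\mu$ satisfying $(A0)$ on which
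$$\W_0(\Law(Y),\mu)\ge1-C/d.$$
\end{thm}

\noindent\textbf{Example 3.1.} Let $Z(\theta):=\int\e^{\langle\theta,x\rangle}\nu(\mathrm dx)$ be the partition function of $\nu$ in the external field $\theta\in\R^d$. By \eqref{dens} and \eqref{score}, a query in $(A2)$ is equivalent to an evaluation of $(Z(\theta),\nabla Z(\theta))$. Take $r=q$. Theorem \ref{T2} then shows that a black-box reduction of sampling to exact weighted counting needs at least $c_0(d/\log d)^{1/4}$ calls, even though each call returns all $d$ marginals. Likewise, Metropolis corrections based on exact densities cannot bring the cost of a diffusion sampler down to $d^{o(1)}$.

\subsection{Proof of Theorem \ref{T2}}

We first extend Lemma \ref{Lint} to the situation where one factor of the target is already known to the sampler.

\begin{lem}\label{Lten}
Let $R\subset[d]$ and $p^1,\dots,p^q\in[-1,1]^d$. There is a list $\Hh$ of at most $M$ points, depending only on these data, such that
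$$\|\Lambda^{\varrho f}\|\le M\,[f]_\Hh\,\|\Lambda^\varrho\|$$
whenever $\Lambda$ is a jet functional at $p^1,\dots,p^q$, $f$ depends only on the coordinates in $R$, and $\varrho$ depends only on the other coordinates.
\end{lem}

\begin{proof}
Let $\bar p$ denote $p$ with its coordinates outside $R$ set to zero. For $\varphi\in\R^\Omega$ put $\bar\varphi(p):=\varphi(\bar p)$. For $T\subset[d]\setminus R$, define $\Lambda_T\varphi:=\Lambda(\varrho\chi_T\bar\varphi)$. The factors $\varrho\chi_T$ and $\bar\varphi$ depend on disjoint coordinates. So, by the product rule, $\Lambda_T$ is a jet functional at $\bar p^1,\dots,\bar p^q$. Also $\Lambda_T(f\chi_S)=0$ unless $S\subset R$. Hence
$$\|\Lambda^{\varrho f}\|^2=\sum_{T\subset[d]\setminus R}d^{-2|T|}\|\Lambda_T^f\|^2,$$
and the same identity holds with $f=1$. Now apply \eqref{int1} to each $\Lambda_T$, with the list assigned to $\bar p^1,\dots,\bar p^q$.
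\end{proof}

By \eqref{dens} and \eqref{score}, it suffices to treat samplers that receive $(\rho(p),\nabla\rho(p))$, provided we add the query $p=0$ to the first round. We include this query in $q$, which affects only $c_0$. As before, we extend the sampler arbitrarily to answers that come from no target. Put
$$k:=r+1,\qquad n:=d/k,\qquad\Delta:=(264\,n\log M)^{1/2},\qquad N_j:=\lceil\e^{5j\Delta}\rceil.$$
If $c_0$ is small, then $k\Delta\le n/200$. Consequently,
\begin{equation}\label{par}
\log N_{j+1}-\log N_j\ge4\Delta,\qquad N_k\e^{-n/16}\le\e^{-n/40}\le M^{-12}.
\end{equation}
Assign the coordinates independently and uniformly to blocks $B_1,\dots,B_k$. By Chernoff's bound,
\begin{equation}\label{sizes}
\PP\big(n/2\le|B_j|\le2n\text{ for all }j\big)\ge1-2k\e^{-n/8}\ge1-M^{-11}.
\end{equation}
Given the blocks, take independent random codes $\Cc_j$ of size $N_j$ on $B_j$, with densities $c_j$. Put
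$$\rho_0:=1,\qquad\rho_j:=c_1\cdots c_j,\qquad D_{a,l}:=c_a\cdots c_{l-1}(c_l-1)\quad(1\le a<l\le k).$$
Then $\rho_l-\rho_{l-1}=\rho_{a-1}D_{a,l}$.

\begin{lem}\label{Lgap}
Let $1\le a<l\le k$. Let $h\in[-1,1]^d$ be a function of $(B_j,c_j)_{j<a}$ and of randomness independent of all blocks and codes. Then $\E\big(1\wedge[D_{a,l}]_h\big)\le CM^{-11}$.
\end{lem}

\begin{proof}
Condition on the variables that determine $h$. The remaining coordinates are assigned independently and uniformly to $B_a,\dots,B_k$. So $I_{B_a}(h)$ and $I_{B_l}(h)$ are sums of independent $[0,1]$-valued variables, with a common mean $\bar I$. On the event in \eqref{sizes} we have $\bar I\le2n$. By Bernstein's inequality, outside an event of probability $M^{-11}+4\e^{-\Delta^2/(6n)}$, both sums are within $\Delta$ of $\bar I$ and all blocks have size at most $2n$.

Now condition also on such blocks. We use the inequality $1\wedge(uv)\le(1+u)(1\wedge v)$ for $u,v\ge0$, and the identity $\e^{-\Delta^2/(24n)}=M^{-11}$.

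If $\bar I\ge\log N_a+2\Delta$, then $I_{B_a}(h)\ge\log N_a+\Delta$. We have
$$[D_{a,l}]_h\le[c_{a+1}\cdots c_{l-1}(c_l-1)]_h\,[c_a]_h.$$
The two factors are independent. The first has mean at most $2\e$, and Lemma \ref{Lcode}(2) applies to the second.

Otherwise $I_{B_l}(h)\le\log N_l-\Delta$, by \eqref{par}. Then we use
$$[D_{a,l}]_h\le[c_a\cdots c_{l-1}]_h\,[c_l-1]_h.$$
Again the factors are independent. The first has mean at most $\e$, and Lemma \ref{Lcode}(1) applies to the second.
\end{proof}

\begin{proof}[Proof of Theorem \ref{T2}]
(a) \emph{The target.} Let $w_0,\dots,w_k$ be independent copies of \eqref{mask}, independent of the blocks and codes. Define
$$F_a:=\rho_aw_k+d^{-2}\sum_{j=0}^{k-1}\rho_{j\wedge a}w_j,\qquad0\le a\le k.$$
Thus $F_a$ involves only the first $a$ blocks and codes. Let $\mathcal E$ be the event that $|B_k|\ge n/2$ and $\max_\Omega|w_j-1|\le\frac12$ for all $j$. By \eqref{pos} and \eqref{sizes}, $\PP(\mathcal E)\ge\frac12$. On $\mathcal E$ we take $\rho:=F_k>0$ as the target. Since $\lambda(\rho_j)=1$ for all $j$,
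\begin{equation}\label{off}
\nu(x_{B_k}\notin\Cc_k)\le3k/d^2\le3/d.
\end{equation}

(b) \emph{Each round reveals at most one block.} Let $P_a^b$ be the joint law of the seed, all blocks and codes, and the answers of the first $a$ rounds, when every query is answered by $(F_b(p),\nabla F_b(p))$. Put
$$\varepsilon_a:=\max_{a\le b\le k}\W_0(P_a^a,P_a^b).$$
Then $\varepsilon_0=0$. We claim that
\begin{equation}\label{rec}
\varepsilon_a\le\varepsilon_{a-1}+CM^{-2},\qquad1\le a\le r.
\end{equation}

The query points of the first $a$ rounds are determined by the seed and the answers of the first $a-1$ rounds. Let $\Hh$ be the list that Lemma \ref{Lten} assigns to these points and to $R=B_a\cup\dots\cup B_k$. Consider the event
$$\mathcal G:=\Big\{\sum_{l=a+1}^k[D_{a,l}]_\Hh\le M^{-7}\Big\}.$$
Under $P_{a-1}^{a-1}$, Lemma \ref{Lgap} applies to every point of $\Hh$. Markov's inequality gives $P_{a-1}^{a-1}(\mathcal G^c)\le CkM^{-3}\le CM^{-2}$. Therefore
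\begin{equation}\label{bad}
P_a^a(\mathcal G^c)=P_{a-1}^a(\mathcal G^c)\le\varepsilon_{a-1}+CM^{-2}.
\end{equation}

Fix blocks, codes and query points for which $\mathcal G$ holds. Let $\Lambda$ be a jet functional at these points. Keeping only the contribution of $w_{a-1}$ to the variance, we get from \eqref{iso} that
$$\sd(\Lambda F_a)\ge d^{-3}\|\Lambda^{\rho_{a-1}}\|.$$
For $b\ge a$, the difference $F_b-F_a$ is a linear combination of the functions $\rho_{a-1}D_{a,l}w_j$, $a<l\le j\le k$, with coefficients in $[0,1]$. By \eqref{iso} and Lemma \ref{Lten},
$$\|\Lambda(F_b-F_a)\|_{L^2}\le2kM^{-6}\|\Lambda^{\rho_{a-1}}\|\le M^{-4}\sd(\Lambda F_a).$$
So on $\mathcal G$ the questions of the first $a$ rounds are $M^{-4}$-good for the oracles $A_{p,i}=\partial_iF_a(p)$ and $A'_{p,i}=\partial_iF_b(p)$. Apply Lemma \ref{Ldom} conditionally on the seed, blocks and codes, and then average. Together with \eqref{bad}, this proves \eqref{rec}.

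(c) \emph{Conclusion.} By \eqref{rec}, $\W_0(P_r^r,P_r^k)\le C/M$. Under $P_r^r$, the output $Y$ is independent of $\Cc_k$ given the blocks. We now use Lemma \ref{Lfar} in $\R^{B_k}$. By \eqref{far2}, \eqref{par} and \eqref{sizes},
$$P_r^k(Y_{B_k}\in\Cc_k^+)\le N_k\e^{-n/16}+M^{-11}+C/M\le C/M.$$
Hence some realization in $\mathcal E$ gives a target for which this event has probability at most $C/M$ over the seed. By \eqref{far1} and \eqref{off}, the $B_k$-marginals of $\Law(Y)$ and $\mu$ are at $\W_0$-distance at least $1-C/d$. So are the full laws.
\end{proof}

\section{Lower bound in $\W_0$ and $\W_1$: the Euler--Maruyama case}

\subsection{Main result and an example}

To include the usual variants of \eqref{EM}, we consider the scheme
\begin{equation}\label{EM2}
Y_{k+1}=a_kY_k+b_ks_{t_k}(Y_k)+\sigma_k\zeta_k,\qquad0\le k<n.
\end{equation}

\begin{enumerate}
\item[$(A3)$] The law of $Y_0$ and the numbers $t_k\ge0$, $a_k,b_k\in\R$, $\sigma_k>0$ do not depend on the target. With $\tau_k:=t_k+\frac1{16}$ and $\omega_k:=b_k^2/(\sigma_k\tau_k)^2$, we have $\sum_{k<n}\omega_k\le\Theta$ for some $\Theta\ge1$.
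\end{enumerate}

\begin{thm}\label{T3}
Let $n\ge1$ and assume $(A3)$. Then there is a target $\mu$ satisfying $(A0)$ such that
$$\D(\Law(Y_n),\mu)\ge1-C(\Theta n/d)^{1/6}.$$
\end{thm}

\noindent\textbf{Example 4.1.} Take any $t_0>\dots>t_n\ge0$, and let $a_k=1$, $b_k=\eta_k$ and $\sigma_k^2\ge\eta_k\tau_{k+1}/\tau_k$. Then
$$\sum_{k<n}\omega_k\le\sum_{k<n}\Big(\frac1{\tau_{k+1}}-\frac1{\tau_k}\Big)\le16.$$
This covers \eqref{EM}. It also covers the sampler of \cite{HJA} with reverse variance equal to the forward one: after its state is multiplied by $\sqrt{1+t_k}$, it has $\sigma_k^2=\eta_k(1+t_{k+1})/(1+t_k)$. Both schemes therefore need $n\ge c_0d$ steps to reach $\W_0$-error $0.99$ on all targets in $(A0)$.

\subsection{Proof of Theorem \ref{T3}}

Here the scheme supplies the Gaussian noise, so the field $w$ is not needed. We mix codes of all sizes, which leaves no noise level where it pays to concentrate the steps. Let $d\ge8$ and $J:=\lfloor d/8\rfloor$. For $1\le j\le J$, let $(X^{j,l})_{l\le2^j}$ be independent random codes of size $2^j$ on $[d]$, with densities $c_j$. Put
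$$V(p):=\frac1J\sum_{j=1}^J\lambda\big((x-p)K_pc_j\big)=\frac1J\sum_{j=1}^J2^{-j}\sum_{l=1}^{2^j}K_p(X^{j,l})(X^{j,l}-p).$$

\begin{lem}\label{Lmix}
For all $p\in(-1,1)^d$ and $\omega\ge0$, we have $\E\big(1\wedge\omega|V(p)|^2\big)\le C\sqrt{\omega/d}$.
\end{lem}

\begin{proof}
We may assume $0<\omega\le d$. Let $u:=\sqrt{d/\omega}\ge1$. Let $V_u$ be the sum defining $V(p)$, restricted to the terms with $K_p(X^{j,l})\le u2^j$. Summing geometric series, we get
\begin{align*}
\PP(V_u\ne V(p))&\le\lambda\Big(\sum_j2^j1_{\{2^j<K_p/u\}}\Big)\le\frac2u,\\
\E|V_u-\E V_u|^2&\le\frac1{J^2}\,\lambda\Big(K_p^2|x-p|^2\sum_j2^{-j}1_{\{2^j\ge K_p/u\}}\Big)\le\frac{2ud}{J^2}.
\end{align*}

To bound the mean, let $X\sim K_p\lambda$ and $\phi(x):=J^{-1}\#\{1\le j\le J:2^j\ge K_p(x)/u\}$. Then $\E V_u=\E[(X-p)\phi(X)]$. Since $\E X=p$ and $\mathrm{Cov}(X)\le I_d$, this gives $|\E V_u|^2\le\Var\phi(X)$. Moreover,
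$$|\phi(x)-\phi(x')|\le J^{-1}\big(1+|\log_2K_p(x)-\log_2K_p(x')|\big),$$
and $\Var\log K_p(X)=\sum_i\psi_{p_i}''(0)\le4d$ by \eqref{psi}. Hence $|\E V_u|^2\le Cd/J^2$. Altogether,
\[\E\big(1\wedge\omega|V(p)|^2\big)\le\frac2u+\frac{C\omega u}d\le C\sqrt{\omega/d}.\qedhere\]
\end{proof}

\begin{proof}[Proof of Theorem \ref{T3}]
(a) Let $\varepsilon:=(\Theta n/d)^{1/6}$. We may assume that $\varepsilon$ is small, so that $d$ is large. Take
$$\rho:=\varepsilon+\frac1J\sum_{j=1}^Jc_j,$$
and let $\Cc$ be the union of the codes. Then $\nu(\Omega\setminus\Cc)\le\varepsilon$ and $|v_\rho|=|V|/\rho\le|V|/\varepsilon$.

Let $P'$ be the path law of \eqref{EM2} for this target. Let $P$ be its path law for the target with $\nu=\lambda$. By \eqref{score}, the $k$-th transitions of the two chains from $y$ are Gaussian with covariance $\sigma_k^2I_d$, and their means differ by $\sigma_ke_k(y)$, where
$$|e_k(y)|^2\le\omega_k\varepsilon^{-2}\,\big|V(\tanh(y/\tau_k))\big|^2.$$

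(b) Fix the codes, and put $\Gamma:=\E_P\sum_{k<n}\big(1\wedge|e_k(Y_k)|^2\big)$. Let $P''$ be the law of the chain that moves as under $P'$ when $|e_k(Y_k)|\le1$, and as under $P$ otherwise. By the chain rule, the relative entropy of $P$ with respect to $P''$ is at most $\Gamma/2$. Pinsker's inequality gives $\W_0(P,P'')\le\sqrt\Gamma/2$. Driving the chains $P'$ and $P''$ by the same noise gives
$$\W_0(P',P'')\le P''\big(|e_k(Y_k)|>1\text{ for some }k\big)\le\Gamma+\sqrt\Gamma/2.$$
Since $\W_0\le1$, it follows that $\W_0(P,P')\le2\sqrt\Gamma$.

(c) The law $P$ does not depend on the codes. By Lemma \ref{Lmix}, the Cauchy--Schwarz inequality and $(A3)$,
$$\E\Gamma\le\frac C\varepsilon\sum_{k<n}\sqrt{\omega_k/d}\le\frac C\varepsilon\sqrt{\Theta n/d}=C\varepsilon^2.$$
Together with (b) and \eqref{far2}, this yields
$$\E\,P'(Y_n\in\Cc^+)\le2^{J+1}\e^{-d/8}+C\varepsilon\le C\varepsilon.$$
Choose codes for which $P'(Y_n\in\Cc^+)\le C\varepsilon$, and apply \eqref{far1}.
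\end{proof}

\end{document}
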